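\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem,microtype,booktabs,array}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ad}{\operatorname{ad}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{introtheorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\title{Irreducibility of the Non-ordinary Eigencurve\\ in the Generic Unobstructed Case}
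\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let \(p\geq11\), and let \(\bar\rho\) be an absolutely irreducible modular
residual representation that is reducible, nonsplit and very generic at
\(p\). We prove that the non-ordinary part of the \(\bar\rho\)-eigencurve is
irreducible whenever \(\bar\rho\) is unobstructed. More generally, we bound
the number of its components in a normal component of the deformation space
by means of the divisor class group. With no hypothesis on the deformation
ring, we show that the two \(p\)-stabilizations of a non-ordinary newform lie
on a common irreducible component, and that passing to critical slope
stabilizations maps the set of Hida families onto the set of non-ordinary
components.
\end{abstract}

\tableofcontents

\section{Introduction}

When Coleman and Mazur constructed the eigencurve, they asked how it breaks
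up into irreducible components \cite{CM}. The main progress on this question
has come from the study of \(U_p\)-slopes. The ghost conjecture of Bergdall
and Pollack \cite{BP} describes all slopes by one explicit power series.
Liu, Truong, Xiao, and Zhao proved it under a genericity hypothesis
\cite{LTXZ1,LTXZ2}, and Wang extended its local form to the tr\`es
ramifi\'ee case \cite{Wang}. In the generic case the theorem implies that
the number of components is finite. We first recall this result.

Let \(p\geq11\), let \(N\) be prime to \(p\), and let \(E/\Q_p\) be a
sufficiently large finite extension, with ring of integers \(\cO\) and
residue field \(\F\). Write \(\omega\) for the mod-\(p\) cyclotomic character
and for its Teichm\"uller lift. Throughout the paper,
\(\bar\rho:G_\Q\to\GL_2(\F)\) is absolutely irreducible, arises from a cusp
form of level \(\Gamma_0(N)\), and satisfies
\begin{equation}\label{eq:generic}
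 \bar\rho|_{I_{\Q_p}}\cong
 \begin{pmatrix}\omega^{a+1}&*\neq0\\0&1\end{pmatrix},
 \qquad 2\leq a\leq p-5 .
\end{equation}
For \(b\in\Z/(p-1)\), let \(\cE_b\) be the part of the reduced eigencurve of
tame level \(\Gamma_0(N)\) with residual representation
\(\bar\rho\otimes\omega^b\). It lies over an open weight disc \(\cW\). Its
ordinary part is empty unless \(b=0\), and the ordinary components of
\(\cE_0\) are the \emph{Hida families}. Let \(G_b(w,T)\) be the ghost series
of \(\bar\rho\otimes\omega^b\), which is written out in
Section~\ref{sec:ghost}.

\begin{introtheorem}[Liu--Truong--Xiao--Zhao, {\cite[Theorems~1.3 and~1.16, Remark~1.4(1)]{LTXZ2}}]
There is an integer \(m\geq1\) such that, for every \(w\in\cW\), the slopes
of overconvergent forms of weight \(w\) belonging to
\(\bar\rho\otimes\omega^b\) are those of \(G_b(w,-)\), each repeated \(m\)
times. For each non-ordinary irreducible component \(Z\) of \(\cE_b\) there
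is an integer \(m(Z)\geq1\) such that the slopes on the fibre of \(Z\) at
\(w\) are the positive slopes of \(G_b(w,-)\), each repeated \(m(Z)\) times.
\end{introtheorem}

The second assertion is stated there for the spectral curve, over which the
eigencurve is finite. The integer \(m\) is the dimension of the
\(\bar\rho\)-part of \(S_{a+2}(\Gamma_0(N))\). Thus there are at most \(m\)
non-ordinary components, and exactly one if \(m=1\). When \(m>1\), slopes do
not decide the number, because all non-ordinary components have the same
Newton polygon up to stretching.

We determine this number from the geometry of the deformation space. Let
\(R\) be the universal ring of deformations of \(\bar\rho\) to
\(\cO\)-algebras which are unramified outside \(Np\) and have determinant
\(\omega^{a+1}\). After a twist, every point of \(\cE_b\) defines a point of
\(\Spec R\). An irreducible component of \(\Spec R\), taken with its reduced
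structure, is \emph{modular} if it contains the point of an eigenform of
level \(\Gamma_0(N)\). Recall that \(\bar\rho\) is \emph{unobstructed} if
\(H^2(G_{\Q,Np},\ad^0\bar\rho)=0\), in which case
\(R\cong\cO[\![x_1,x_2]\!]\).

\begin{theorem}[Irreducibility]\label{thm:main}
If \(\bar\rho\) is unobstructed, then the non-ordinary part of \(\cE_b\) is
geometrically irreducible for every \(b\).

More generally, let \(X\) be a normal modular component of \(\Spec R\), and
let \(t\) be the rank of the subgroup of \(\operatorname{Cl}(X)\) generated
by the Hida families in \(X\). Then the number of non-ordinary components of
\(\cE_b\) mapping into \(X\) lies between \(1\) and \(t+1\). In particular
it equals \(1\) if \(X\) is \(\Q\)-factorial.
\end{theorem}

There is no restriction on \(m\). In the unobstructed case, the infinite
fern of Gouv\^ea and Mazur \cite{GM} therefore consists of its Hida families
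and one further irreducible curve. The next two theorems make no assumption
on \(R\). The first concerns the double points of the fern.

\begin{theorem}[Twin points]\label{thm:twins}
Let \(F\) be a non-ordinary newform of weight at least \(2\) on
\(\Gamma_0(N')\), where \(N'\mid N\), with residual representation
\(\bar\rho\otimes\omega^b\). Then the two \(p\)-stabilizations of \(F\) lie
on a common irreducible component of \(\cE_b\).
\end{theorem}

\begin{theorem}[Control by Hida families]\label{thm:hida}
For each Hida family \(\cI\) there is a unique component \(Y(\cI)\) of
\(\cE_0\) which contains the critical slope stabilizations of all newforms
in \(\cI\) of level prime to \(p\) and weight greater than \(p\). Every
non-ordinary component \(Y\) of \(\cE_0\) arises in this way, and
\[
 m(Y)=\sum_{Y(\cI)=Y}\deg(\cI/\cW).
\]
The number of non-ordinary components of \(\cE_b\) is independent of \(b\).
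It is therefore at most the number of Hida families.
\end{theorem}

The proof has three steps. First, we extend the ghost series to negative
indices and find that its Newton polygon is invariant under certain large
shifts. Together with the theta operator, this shows that, as the slope
tends to infinity, a component of the eigencurve converges in the
deformation space to a union of components. Second, a shift turns an oldform
into a pair of branches near a Steinberg weight. These branches are joined
inside the eigencurve, and passing to the limit gives
Theorems~\ref{thm:twins} and~\ref{thm:hida}. Third, if there were two
components, an equation for a Hida family attached to one would have too few
zeros on the other. We obtain a contradiction by following its valuation
over four branches of small slope.

Several ideas have earlier sources. Twin points were used by Gouv\^ea and
Mazur to prove density, and by Newton and Thorne \cite{NT1} to pass between
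components. Coleman and Stein \cite{CS} constructed convergent sequences of
eigenforms with slopes tending to infinity. The function \(L\) in
Section~\ref{sec:twins} is a difference quotient for the
\(\mathcal L\)-invariant, whose slopes were computed from the ghost series
by An \cite{An}.

We do not treat representations that are split, non-generic or irreducible
at \(p\). We also leave open whether every modular component \(X\) carries
exactly one non-ordinary component.

\section{Notation and arithmetic input}\label{sec:setup}

We fix our conventions and state the results on eigenforms and Galois
representations that will be used.

\begin{enumerate}[label=(\arabic*)]
\item The valuation \(v\) satisfies \(v(p)=1\). We take \(E\) large enough
that the finitely many components of the \(\cE_b\) are geometrically
irreducible. Fibres and functions on a component are always taken on its
normalization.

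\item For \(k\in\Z\) and a root of unity \(\zeta\) of \(p\)-power order, put
\[
 w_{k,\zeta}=\zeta\exp(p(k-2))-1,\qquad w_k=w_{k,1}.
\]
Then \(v(w_k-w_{k'})=1+v(k-k')\), and the \(w_k\) are dense in \(p\Z_p\).
Let \(\cA\) be the annulus \(0<v(w)<1\). The closed disc
\(v(w-w_0)\geq y\) is said to have \emph{depth} \(y\).

\item A point \(z\in\cE_b\) has a weight \(w(z)\), a \(U_p\)-eigenvalue
\(U(z)\), and a Galois representation \(\rho_z\). Define
\[
 \pi:\cE_b\longrightarrow\mathfrak X=(\operatorname{Spf}R)^{\mathrm{rig}},
 \qquad
 z\longmapsto\rho_z\otimes\omega^{-b}\langle\det\rho_z\rangle^{-1/2},
\]
where brackets denote the pro-\(p\) part. The representation \(\rho_z\) is
recovered from \(b\), \(w(z)\) and \(\pi(z)\). Elements of \(R\) pull back
to functions bounded by \(1\).

\item Put \(k=2+p^{-1}\log(1+w(z))\). The Sen weights of \(\rho_z\) are
\(0\) and \(k-1\), and \(U(z)\) is an eigenvalue of Frobenius on
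\(D_{\mathrm{cris}}(\rho_z^\vee)\) \cite[Theorem~6.3]{Kis}. Hence \(z\) is
determined by \(\rho_z\) if \(k\notin\Z\). If \(\rho_z\) belongs to a
newform of level prime to \(p\), then \(z\) is one of its stabilizations.

\item Each component \(Y\) has a conductor \(N_Y\mid N\), namely the tame
level of the newform at a general classical point. By Atkin--Lehner theory,
\(Y\) occurs in the overconvergent forms of tame level \(N'\mid N\) with
multiplicity the number of divisors of \(N'/N_Y\), and does not occur if
\(N_Y\nmid N'\). If \([N']\) denotes the cycle formed with these
multiplicities, M\"obius inversion gives
\begin{equation}\label{eq:mobius}
 \sum_Y Y=\sum_{N'\mid N}\mu(N/N')\,[N'].
\end{equation}

\item Overconvergent eigenforms of weight \(k\geq2\) and slope less than
\(k-1\) are classical. For any nebentypus, \(\theta^{k-1}\) maps
overconvergent cusp forms of weight \(2-k\) injectively to weight \(k\). It
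raises slopes by \(k-1\) and twists Galois representations by the
\((k-1)\)-st power of the cyclotomic character \cite{Col1,Col2}.

\item Let \(\rho\) be the representation at a classical point of weight at
least \(2\). It is not of CM type, by \eqref{eq:generic}. Therefore
\(H^1_g(\Q,\ad^0\rho)=H^1_f(\Q,\ad^0\rho)=0\) by \cite{NT2}. By
Poitou--Tate duality, the local ring of \(\Spec R\) at the corresponding
point is regular of dimension two. Thus modular components have dimension
three, and each component of \(\cE_b\) maps into a unique component of
\(\Spec R\).

\item Write the universal representation in a basis which lifts that of
\eqref{eq:generic} and diagonalizes an element of inertia with distinct
residual eigenvalues. The lower left entries of \(G_{\Q_p}\) define the
locus \(D\subset\Spec R\) of deformations reducible at \(p\). Let
\(\bar\chi_1,\bar\chi_2\) be the diagonal characters of
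\(\bar\rho|_{G_{\Q_p}}\). The number of generators of the ideal of \(D\) is
at most \(\dim H^1(G_{\Q_p},\bar\chi_2\bar\chi_1^{-1})=1\). We fix a
generator \(f\).
\end{enumerate}

\begin{proposition}\label{prop:reducible}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item If \(z\in\cE_b\) is non-ordinary and \(f(z)=0\), then
\(w(z)=w_{k,\zeta}\) and \(v(U(z))=k-1\) for some \(\zeta\) and some integer
\(k\geq2\).
\item Let \(Y\) be open and closed in \(\cE_b|_{\cA}\) and finite over
\(\cA\), with \(v(U)=\lambda v(w)\) for a constant \(\lambda>0\). Then
\(v(f)\to0\) on \(Y\) as \(v(w)\to0\).
\item The Hida families have distinct two-dimensional Zariski closures in
\(D\). Exactly one irreducible component of \(D\) passes through the image
of an ordinary point of weight \(w_2\).
\end{enumerate}
\end{proposition}

\begin{proof}
In (1), item (4) above shows that one of the two characters of
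\(\rho_z^\vee|_{G_{\Q_p}}\) is crystalline with Frobenius \(U(z)\). The slope
of a crystalline character is an integer and equals its weight. It is
positive here, so it equals \(k-1\).

For (2), the slope decomposition extends \(Y\) to a part of the extended
eigencurve \cite{JN} which is finite over a neighbourhood of the
characteristic \(p\) point of weight space. Let \(x\) be one of its
characteristic \(p\) points, so that \(|U(x)|<1\). Bellovin's interpolation
theorem \cite{Bel} states that the triangulation of the eigencurve extends
to \(x\), with the specialized parameters. Hence the
\((\varphi,\Gamma)\)-module of \(\rho_x^\vee\) contains a nonzero vector on
which \(\varphi=U(x)\). If \(f(x)=0\), the same is true of an \'etale
subquotient of rank one. In characteristic \(p\) this gives a nonzero
Laurent series with \(h(T^p)=u\,h(T)\) and \(|u|\neq1\), which is impossible
by comparing coefficients. Thus \(f\) is a unit over a smaller neighbourhood
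of the boundary point, and there \(v(f)\leq Cv(w)\) for a constant \(C\).

For (3), the quotient character of \(G_{\Q_p}\) is defined over \(R/(f)\).
On the ordinary locus it determines both \(w\) and \(U\). So \(R/(f)\)
surjects onto the ordinary Hecke algebra, which is finite and torsion free
over \(\cO[\![w]\!]\) \cite{Hida}. This proves the first assertion. An
ordinary point of weight \(w_2\) is classical. A tangent vector to \(D\)
there, along which the quotient character is constant on inertia, is a twist
of an ordinary deformation of constant weight. It lies in \(H^1_g=0\). The
tangent space of \(D\) therefore has dimension one, and \(D\) is regular at
this point.
\end{proof}

\section{The ghost series and its shifts}\label{sec:ghost}

We rewrite the dimension formulas of \cite[Propositions~4.1 and~4.7]{LTXZ1}
in terms of the degrees of the power basis. In this form they make sense for
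negative weights and indices, and their behaviour under translation becomes
visible.

Fix \(b\). Enumerate the integers congruent to \(b\) or \(a+b\) modulo
\(p-1\) as
\[
 \cdots<\nu_{-1}<\nu_0<0\leq\nu_1<\nu_2<\cdots,
\]
and put
\[
 \kappa(\nu)=
 \begin{cases}
 (p+1)\nu+a+2,&\nu\equiv b,\\
 (p+1)\nu+2p-a,&\nu\equiv a+b.
 \end{cases}
\]
An integer \(k\) is \emph{relevant} if \(k\equiv a+2b+2\pmod{p-1}\). For
relevant \(k\), define \(j=j(k)\), \(u=u(k)\) and \(u'=u'(k)\) by
\[
 \nu_n+\nu_{2j+1-n}=k-2\quad(n\in\Z),\qquad
 u=\max\{n:\kappa(\nu_n)\leq k\},\qquad u'=2j-u .
\]
For \(k\geq2\), the cited formulas say that \(d_k^{\mathrm{Iw}}=2j\) and
\(d_k^{\mathrm{ur}}=u\). For \(n\in\Z\), put
\[
 m_n(k)=\tfrac12|n-u|+\tfrac12|n-u'|-|n-j|\geq0,\qquad
 g_n(w)=\prod_{k\text{ relevant}}(w-w_k)^{m_n(k)} .
\]
We add a superscript \(b\) when necessary.

One has \(j(k+p-1)=j(k)+1\), and substitution shows that \(u=0\) when
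\(j=0\). Consecutive values of \(\kappa(\nu_n)\) differ by \((p-1)(a+2)\) or
\((p-1)(p-1-a)\), so \(u\) increases by at most one when \(j\) increases by
four. Hence \(u\) lies between \(0\) and \(j\). It follows that \(g_0=1\),
that only weights \(k\geq2\) contribute when \(n>0\), and that
\[
 G_b(w,T)=\sum_{n\geq0}g_n(w)T^n .
\]
It also follows that \(g_n=1\) for at most one \(n\neq0\). Indeed, this
requires \(u(k)=j(k)=n\) for some \(k\). For \(n>0\), the latter equality
occurs only when \(n=1\), \(b=0\) and \(k=a+2\).

For a relevant \(k\geq2\) and \(|\ell|\leq j-u\), put
\[
 \Delta'_{k,\ell}=v\bigl(g_{j+\ell,\widehat k}(w_k)\bigr)-\tfrac{k-2}2\ell,
 \qquad g_{n,\widehat k}=g_n/(w-w_k)^{m_n(k)} .
\]
For \(1\leq\ell\leq j-u\), let \(\delta_{k,\ell}\) be the slope on
\([\ell-1,\ell]\) of the lower convex hull of the points
\((i,\Delta'_{k,i})\). For \(n\geq0\), let \(\cV_n\subset\cW\) be the set on
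which \(n\) is a vertex of the Newton polygon of \(G_b\).

\begin{proposition}[Liu--Truong--Xiao--Zhao]\label{prop:ghost}
Let \(k\geq2\) be relevant.
\begin{enumerate}[label=(\arabic*)]
\item At \(w_k\), the first \(u\) slopes are at most \((k-1)/(p+1)\), and
the next \(u'-u\) equal \((k-2)/2\). For \(n\leq u\), the \(n\)-th and
\((2j+1-n)\)-th slopes have sum \(k-1\). The slopes after the \(2j\)-th are
\(k-1\) plus those of \(G_{b+1-k}(w_{2-k},-)\).
\item One has \(\Delta'_{k,\ell}=\Delta'_{k,-\ell}\) and
\(\delta_{k,\ell}\geq\ell+\frac12\). If \(k'\neq k\) is relevant and
\(|u(k')-j(k)|\leq\ell-1\), then
\(\delta_{k,\ell}\geq v(w_k-w_{k'})+\ell-\frac12\).
\item The complement of \(\cV_n\) is the union, over the finitely many \(k\)
with \(m_n(k)>0\), of the closed discs with centre \(w_k\) and depth
\(\delta_{k,|n-j(k)|+1}\).
\end{enumerate}
\end{proposition}

These statements are \cite[Propositions~4.18 and~4.28, Theorem~5.19]{LTXZ1}
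and \cite[Proposition~2.22]{LTXZ2}. We call the discs in (3) the
\emph{holes} of the index \(n\). They have depth greater than one. Thus
every \(\cV_n\) is connected and contains \(\cA\), and over \(\cA\) the
\(n\)-th slope is \(\lambda_nv(w)\), where
\(\lambda_n=\deg g_n-\deg g_{n-1}\).

For \(K\in\Z\), the \emph{index shift} \(q\) attached to \(b\) and \(K\) is
defined by \(\nu^{b+K}_{n+q}=\nu^b_n+K\).

\begin{lemma}\label{lem:shift}
Let \(K\) be a positive multiple of \(p\).
\begin{enumerate}[label=(\arabic*)]
\item One has \(\lambda^{b+K}_{n+q}=\lambda^b_n+K(p-1)/p\) for all
\(n\in\Z\).
\item Suppose that \(v(w-x)<v(K)\) for all \(x\in p\Z_p\). For \(n\geq0\),
one has \(w\in\cV^{b+K}_{n+q}\) if and only if \(w\in\cV^b_n\).
\end{enumerate}
\end{lemma}

\begin{proof}
For every integer \(K\), the definitions give
\begin{equation}\label{eq:shift}
 j^{b+K}(k+2K)=j^b(k)+q,\qquad u^{b+K}(k+(p+1)K)=u^b(k)+q .
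\end{equation}
Apply this to \(K/p\), which is congruent to \(K\) modulo \(p-1\) and has
index shift \(q-2K/p\). Since \(j(k+p-1)=j(k)+1\), we obtain
\begin{equation}\label{eq:shift2}
 (u')^{b+K}\bigl(k+(p+1)K/p\bigr)=(u')^b(k)+q .
\end{equation}
Next,
\[
 m_n(k)-m_{n-1}(k)
 =\mathbf 1_{u(k)<n}+\mathbf 1_{u'(k)<n}-2\cdot\mathbf 1_{j(k)<n}.
\]
Hence \((p-1)\lambda_n=k_1+k_2-2k_3\), where \(k_1,k_2,k_3\) are the least
relevant integers at which \(u,u',j\), respectively, are at least \(n\).
The shift increases this expression by
\((p+1)K+(p+1)K/p-4K=(p-1)^2K/p\), which proves (1).

The second difference of \(n\mapsto v(g_n(w))\) is
\[
 \sum_{u(k)=n}v(w-w_k)+\sum_{u'(k)=n}v(w-w_k)-2\sum_{j(k)=n}v(w-w_k).
\]
By \eqref{eq:shift} and \eqref{eq:shift2}, the shift moves each \(w_k\) in
these sums by an element of valuation at least \(v(K)\). Under the
hypothesis of (2), no term changes. Therefore
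\(v(g^{b+K}_{n+q}(w))-v(g^b_n(w))\) is an affine function of \(n\in\Z\), and
the two polygons indexed by \(\Z\) have corresponding vertices.

It remains to compare a polygon indexed by \(\Z\) with that of \(G_b\). The
ordinates are nonnegative, and they grow quadratically in \(|n|\) by (1).
They vanish at \(n=0\) and for at most one other \(n\). So \(0\) is a
vertex, and the vertices with \(n\geq0\) are exactly those of \(G_b(w,-)\).
\end{proof}

\section{Limits of irreducible components}\label{sec:limits}

Lemma~\ref{lem:shift} concerns only Newton polygons. We now show that the
Galois representations have the same approximate periodicity, and that it
respects the decomposition into components.

\begin{notation}
Let \(Y\) be a union of components of \(\cE_b\), and let \(J=(n_1,n_2]\) be
an interval of positive integers. Over \(\cV_{n_1}\cap\cV_{n_2}\), the
slopes with indices in \(J\) cut out an open and closed subspace \(Y_J\) of
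\(Y\), which is finite and flat over the base. We call
\(Y_n=Y_{(n-1,n]}\) the \(n\)-th \emph{sheet}. The spaces \(Y_{(0,n]}\) form
an admissible covering of \(Y\).

Let \(Y_J(w)\) be the zero-cycle on \(\mathfrak X\) obtained by applying
\(\pi\) to the fibre at \(w\). Fix finitely many generators \(x_i\) of the
maximal ideal of \(R\). The cycles \(Y_J(w)\) are encoded by the \emph{Chow
polynomial}
\[
 \operatorname{Nm}_{Y_J/\cW}\Bigl(T-\sum_i x_iT_i\Bigr),
\]
whose coefficients are analytic functions of \(w\), defined over \(E\) and
bounded by \(1\). Convergence of cycles means convergence of their Chow
polynomials.
\end{notation}

\begin{lemma}\label{lem:theta}
Let \(K>0\), let \(\zeta\) have order \(p^e\) with \(1\leq e\leq v(K)\), and
put \(k=1+K/p^e\). Then, for every \(n\geq1\),
\[
 (\cE_{b+K})_{n+q}(w_{k,\zeta})=(\cE_b)_n(w_{2-k,\zeta}).
\]
\end{lemma}

\begin{proof}
Both weights have valuation \(y=1/(p^{e-1}(p-1))\). By
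Lemma~\ref{lem:shift}(1),
\(\lambda^{b+K}_{n+q}y=\lambda_n^by+k-1\). Also \(k-1\equiv K\pmod{p-1}\).
Thus, in every tame level \(N'\mid N\), the operator \(\theta^{k-1}\)
injects the \(n\)-th slope space for \(b\) into the \((n+q)\)-th slope space
for \(b+K\). Their dimensions are the multiplicities \(m\) of the ghost
theorem for these two twists. As \(b\) and \(K\) are arbitrary, all these
multiplicities are equal, and the injection is an isomorphism. It does not
change the image under \(\pi\). Now apply \eqref{eq:mobius}.
\end{proof}

\begin{proposition}\label{prop:limit}
Fix \(b\) and \(b'\). Let \(K_r\equiv b'-b\pmod{p-1}\) be positive integers
with \(v(K_r)\to\infty\), and let \(q_r\) be their index shifts. After
passing to a subsequence, the components of \(\cE_b\) can be partitioned
into unions \(Z^b\), indexed by the non-ordinary components \(Z\) of
\(\cE_{b'}\), with the following properties.
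\begin{enumerate}[label=(\arabic*)]
\item If \(J=(n_1,n_2]\) and
\(w\in(\cV^b_{n_1}\cap\cV^b_{n_2})\smallsetminus p\Z_p\), then
\(Z_{J+q_r}(w)\to Z^b_J(w)\).
\item If \(Z\) maps into a component \(X\) of \(\Spec R\), then so does
\(Z^b\).
\item Each \(Z^b\) contains exactly one non-ordinary component.
\end{enumerate}
In particular, the number of non-ordinary components of \(\cE_b\) mapping
into \(X\) does not depend on \(b\).
\end{proposition}

\begin{proof}
Fix \(n\). By Lemma~\ref{lem:shift}(2), the Chow polynomial of
\(Z_{(q_r,n+q_r]}\) is defined, for large \(r\), on any given affinoid of
\(\cV_n^b\smallsetminus p\Z_p\). Restriction to an inner affinoid is a
compact operator, and \(E\) is locally compact. By a diagonal argument we
may therefore assume that these polynomials converge, uniformly on
affinoids, to polynomials \(P_{Z,n}\), for all \(Z\) and \(n\).

The coefficients of \(P_{Z,n}\) extend to \(\cV_n^b\). Indeed, cover
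\(p\Z_p\cap\cV_n^b\) by finitely many discs of depth \(y\). In the
Mittag-Leffler decomposition \cite[Proposition~2.2.6]{FvdP} of a function
bounded by \(1\), the polar parts at these discs are \(O(p^{-y})\) on a
fixed affinoid. Letting \(y\to\infty\) gives the extension.

Let \(P_n\) be the Chow polynomial of \((\cE_b)_{(0,n]}\). Fix
\(\zeta\neq1\), apply Lemma~\ref{lem:theta} to \(K_r\), and let
\(r\to\infty\). Both weights tend to \(w_{1,\zeta}\), so \(\prod_ZP_{Z,n}\)
and \(P_n\) agree at \(w_{1,\zeta}\). A nonzero bounded function on \(\cA\)
defined over \(E\) has only finitely many zeros with \(v(w)\leq1/2\). Hence
\begin{equation}\label{eq:factor}
 \prod_ZP_{Z,n}=P_n .
\end{equation}

By Section~\ref{sec:setup}(4), the map \(\pi\) is injective on a general
fibre. So \(P_n\) is squarefree, and its irreducible factors correspond to
the connected components of the normalized curve \((\cE_b)_{(0,n]}\).
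Equation \eqref{eq:factor} partitions these components. Over \(\cA\), the
polynomial \(P_{Z,n}\) divides \(P_{Z,n'}\) for \(n\leq n'\). The partitions
for \(n\) and \(n'\) thus agree over \(\cA\), and hence over the connected
set \(\cV_n^b\cap\cV_{n'}^b\). They glue to a partition of the normalization
of \(\cE_b\) into open and closed subsets \(Z^b\). This proves (1), and (2)
follows because \(X\) is closed.

Every sheet of \(Z^b\) has degree \(m(Z)>0\), so \(Z^b\) contains a
non-ordinary component. Thus \(\cE_b\) has at least as many non-ordinary
components as \(\cE_{b'}\). Interchanging \(b\) and \(b'\) gives equality,
which proves (3). The last assertion follows from (2) and (3).
\end{proof}

\begin{notation}\label{not:limits}
For each \(b\), let \(\gamma_b\) be the integer in \([p-1,2p-3]\) congruent
to \(-b\) modulo \(p-1\). Apply Proposition~\ref{prop:limit} with \(b'=0\)
and \(K_r=\gamma_bp^r\), using one subsequence for all \(b\). From now on,
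\(Z\) denotes a non-ordinary component of \(\cE_0\), and
\(Z^b\subset\cE_b\) are its limits. We write \(\cH_Z=Z^0_1\) for the
ordinary part of \(Z^0\). It has degree \(m(Z)\) over \(\cW\), and the
\(\cH_Z\) partition the Hida families.
\end{notation}

\section{Twin points}\label{sec:twins}

The main result of this section says that sheets of degrees \(\nu\) and
\(k-2-\nu\) in the limits of \(Z\) meet in \(\mathfrak X\) at weight \(k\).
We allow the two sheets to belong to different twists, since this is needed
in Section~\ref{sec:main}.

\begin{proposition}\label{prop:twin}
Let \(k\geq2\) and \(b+b'\equiv k-2-a\pmod{p-1}\). Let \(J=(n_1,n_2]\) and
\(J'=(n_1',n_2']\) be nonempty intervals of positive integers such that
\[
 \{\nu^{b'}_n:n\in J'\}=\{k-2-\nu^b_n:n\in J\},\qquad
 w_k\in\cV^b_{n_1}\cap\cV^b_{n_2}\cap\cV^{b'}_{n'_1}\cap\cV^{b'}_{n'_2}.
\]
If \(b=b'\), assume also that \(n_2\leq u(k)<j(k)\). Then
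\[
 Z^b_J(w_k)=Z^{b'}_{J'}(w_k).
\]
\end{proposition}

\begin{proof}
Let \(r\) be large. Put \(K=\gamma_bp^r\) and \(K'=\gamma_{b'}p^r\), with
index shifts \(q\) and \(q'\). We may assume \(K\leq K'<2K\). The weight
\(k^*=k+K+K'\) is relevant for \(\cE_0\). Put
\[
 j^*=j(k^*),\qquad u^*=u(k^*),\qquad \delta_\ell=\delta_{k^*,\ell},\qquad
 s=w-w_{k^*}.
\]
The shifted intervals are mirror images:
\[
 J+q=(j^*-\ell_2,j^*-\ell_1],\qquad J'+q'=(j^*+\ell_1,j^*+\ell_2].
\]
We call the corresponding parts of \(Z\) the lower and upper \emph{arms}.
Since \(u^*\sim2k^*/(p^2-1)\) and \(q\sim2K/(p-1)\), we have
\(\ell_2<j^*-u^*\). We claim that
\begin{equation}\label{eq:deep}
 \ell_1\geq1,\qquad\delta_{\ell_1+1}\geq r+\tfrac52 .
\end{equation}
If \(b\neq b'\), then \(\ell_1\geq p^r/(p-1)-O(1)\), and we use
\(\delta_\ell\geq\ell\). If \(b=b'\), then
\(\ell_1=j(k)-n_2\geq j(k)-u(k)\geq1\). By \eqref{eq:shift}, the weight
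\(k'=k+(p+1)K\) satisfies \(|u(k')-j^*|\leq\ell_1\), and
\(v(w_{k'}-w_{k^*})\geq r+1\). So \eqref{eq:deep} follows from
Proposition~\ref{prop:ghost}(2).

\emph{The other holes.}
Fix \(M>0\). We show that there is a closed disc \(B\) about \(w_k\),
independent of \(r\), with the following property for large \(r\). If a hole
of one of the four indices \(j^*\pm\ell_i\) meets \(B\) and has centre
\(w_{k'}\neq w_{k^*}\), then
\begin{equation}\label{eq:side}
 \text{its depth is at least }M+v(w_{k'}-w_{k^*}).
\end{equation}
We call these the \emph{side holes}.

Consider the index \(n_i+q\); the indices \(n_i'+q'\) are treated in the
same way. Write \(k'=k_0+2K\), with \(k_0\) relevant for \(b\). Then
\(k_0\neq k\). Indeed, \(k\) is relevant for \(b\) only if \(b=b'\), and in
that case \(k_0=k\) means \(k'=k^*\). Now
\(k'-k^*=(k_0-k)+(K-K')\), where \(p^r\) divides \(K-K'\) and
\(|K-K'|\leq(p-2)p^r\). Distinguishing whether \(p^r\) divides \(k_0-k\), we
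find
\[
 v(w_{k'}-w_{k^*})\leq2+\log_p|k_0-k| .
\]
The depth of the hole is at least \(|n_i-j^b(k_0)|\), which grows linearly
in \(|k_0|\). So \eqref{eq:side} holds outside a finite set of \(k_0\)
independent of \(r\). Choose \(B\) inside the four sets \(\cV\) of the
statement, avoiding \(w_{k_0}\) for these finitely many \(k_0\). For large
\(r\), the corresponding centres \(w_{k'}\) lie outside \(B\). If such a
hole met \(B\), it would contain \(B\), contrary to
Lemma~\ref{lem:shift}(2). This proves \eqref{eq:side}.

\emph{Joining the two arms.}
Let \(B_0\) be the disc \(v(s)\geq y_0\), where \(y_0=r+\frac94\). Suppose
that \(k'\neq k^*\) and \(m_n(k')>0\) for some \(0\leq n\leq2j^*\). Then
\(2\leq k'<\kappa(\nu_{2j^*})\leq(p+1)k^*\). As \(k^*<4p^{r+1}\), the integer
\(|k'-k^*|/(p-1)\) is less than \(p^{r+2}\). Hence
\(v(w_{k'}-w_{k^*})\leq r+2\), and \(w_{k'}\notin B_0\). It follows that no
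side hole meets \(B_0\). It also follows that \(u^*\) and \(2j^*-u^*\),
which are vertices at \(w_{k^*}\), are vertices on all of \(B_0\).

For \(w\in B_0\) with \(v(s)=y\), and \(|\ell|\leq j^*-u^*\), we have
\[
 v(g_{j^*+\ell}(w))
 =\Delta'_{k^*,\ell}+\tfrac{k^*-2}2\ell+(j^*-u^*-|\ell|)y .
\]
By the symmetry of \(\Delta'\), the slopes between the two vertices are
\begin{equation}\label{eq:newslopes}
 \tfrac{k^*-2}2\pm\max\{\delta_\ell-y,0\},\qquad1\leq\ell\leq j^*-u^* .
\end{equation}
At \(y=y_0\), the indices \(j^*\pm\ell_i\) are vertices, since by
\eqref{eq:deep} no hole contains \(w\). Hence
\(\delta_{\ell_i+1}>\max\{\delta_{\ell_i},y_0\}\) for \(i=1,2\).

The overconvergent forms with the slopes \eqref{eq:newslopes} form a finite
projective \(\cO(B_0)\)-module. Its fibre at \(s=0\) is classical of slope
\((k^*-2)/2\). It contains no \(p\)-old form, because \(k^*/2\) is not a
slope by Proposition~\ref{prop:ghost}(1). Therefore \(U^2=p^{k^*-2}\) on
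this fibre, and
\[
 L=\frac{U^2-p^{k^*-2}}{sU}
\]
is an endomorphism of the module. Being integral over \(\cO(B_0)\), it is an
analytic function on the normal curve \(Z_{(u^*,2j^*-u^*]}|_{B_0}\).

At a point belonging to the index \(\ell\) in \eqref{eq:newslopes},
\[
 v(L)=\tfrac{k^*-2}2-\delta_\ell\quad\text{if }\delta_\ell>y,\qquad
 v(L)\geq\tfrac{k^*-2}2-y\quad\text{otherwise}.
\]
Thus, for \(y\) close to \(y_0\), the Newton polygon of the characteristic
polynomial of \(L\) has a vertex separating the indices \(\ell>\ell_i\) from
the others. The coefficient at this vertex has valuation independent of
\(w\) on an annulus \(y_0\leq v(s)<y_0+\epsilon\), so it has no zero in
\(B_0\). By the maximum principle, the other coefficients satisfy on \(B_0\)
the bounds that they satisfy on \(v(s)=y_0\). Both vertices therefore
persist over all of \(B_0\). The part between them is an open and closed
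subspace \(Y_0\), which coincides with the union of the two arms over
\(y_0\leq v(s)<\delta_{\ell_1+1}\).

Gluing \(Y_0\) to the two arms gives a subspace \(Y\subset Z\) which is
finite and flat over the complement of the side holes in \(B\). Its degree
\(d=2(n_2-n_1)m(Z)\) does not depend on \(r\) or \(M\).

\emph{Comparison of the two arms.}
Let \(y_1\) be the depth of \(B\). Consider the connected affinoid
\[
 \Omega=\bigl\{w:\ v(s)\geq y_1+M,\quad
 v(w-w_{k'})\leq v(w_{k^*}-w_{k'})\text{ for every side hole}\bigr\}.
\]
It contains \(B_0\) for large \(r\). By \eqref{eq:side} and the
Mittag-Leffler decomposition, a function bounded by \(1\) on the complement
of the side holes in \(B\) is constant modulo \(p^M\) on \(\Omega\). Apply
this to the coefficients of the characteristic polynomial of \(x_i\) on
\(Y\). The values of \(x_i\) on \(Y|_\Omega\) then lie in at most \(d\)
discs of depth \(M/d\). So every \(x_i\) is constant modulo \(p^{M/d}\) on
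each geometric connected component \(C\) of \(Y|_\Omega\).

Over the connected set \(\Omega\cap\{v(s)<\delta_{\ell_1+1}\}\), let \(d^-\)
and \(d^+\) be the degrees of the intersections of \(C\) with the lower and
upper arms. The norm of \(U\) from \(C|_{B_0}\) is a unit on a disc, so its
valuation is constant. By \eqref{eq:newslopes}, the derivative of this
valuation with respect to \(y\) is \(d^--d^+\). Hence \(d^-=d^+\), and the
Chow polynomials of the two arms are congruent modulo \(p^{M/d}\).

Choose \(w_\star\), independently of \(r\), such that \(v(w_\star-w_k)\)
exceeds \(y_1+M\) and is not an integer. For large \(r\), it lies in
\(\Omega\cap\{v(s)<\delta_{\ell_1+1}\}\). Letting \(r\to\infty\) and using
Proposition~\ref{prop:limit}(1), we see that the Chow polynomials of
\(Z^b_J\) and \(Z^{b'}_{J'}\) are congruent modulo \(p^{M/d}\) at
\(w_\star\). As \(M\to\infty\), the point \(w_\star\) tends to \(w_k\), and
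the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:twins} and~\ref{thm:hida}]
Let \(F\) be a newform of weight \(k\) and level dividing \(N\), with
residual representation \(\bar\rho\otimes\omega^b\). Suppose that \(F\) is
non-ordinary or that \(k>p\). Let \(F_\alpha,F_\beta\) be its
stabilizations, with \(v(\alpha)\leq v(\beta)\). Both valuations are ghost
slopes, and their sum is \(k-1\). By Proposition~\ref{prop:ghost}(1), the
indices of slope \(v(\alpha)\) form an interval \(J\subset(0,u(k)]\).
Moreover \(u(k)<j(k)\), since equality occurs only for ordinary forms of
weight \(a+2\).

Let \(J'\) be the image of \(J\) under \(n\mapsto2j+1-n\). Its endpoints are
vertices at \(w_k\), by the same proposition. For the endpoint \(2j\), this
uses the fact that \(b\) and \(b+1-k\) are not both zero.
Proposition~\ref{prop:twin} gives \(Z^b_J(w_k)=Z^b_{J'}(w_k)\) for every
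\(Z\). If \(F_\alpha\) lies on \(Z^b\), then \(Z^b\) therefore has a point
of slope \(v(\beta)\) with Galois representation \(\rho_F\). By
Section~\ref{sec:setup}(4), this point is \(F_\beta\). Since \(Z^b\)
contains only one non-ordinary component, this proves
Theorem~\ref{thm:twins}.

For \(\cI\subset\cH_Z\), let \(Y(\cI)\) be the non-ordinary component of
\(Z^0\). We have just shown that it contains the required critical slope
points. By \eqref{eq:mobius}, the cycle
\(\sum_Z\cH_Z(w_k)=\sum_ZZ^0_{2j}(w_k)\) contains each ordinary newform
exactly once. So each of these points lies on only one component, which
proves uniqueness. All sheets of \(Z^0\), including \(\cH_Z\), have the same
degree. This gives the formula for \(m(Y)\), and the remaining assertions of
Theorem~\ref{thm:hida} follow from Proposition~\ref{prop:limit}.
\end{proof}

\section{The first sheets and the irreducibility theorem}\label{sec:main}

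It remains to show that different \(\cH_Z\) cannot be separated by a
function on the deformation space. A sheet of large slope has many holes,
and the valuation of a function on it is hard to control. We therefore work
with four sheets of small slope, for which all holes can be listed.

\subsection{Functions vanishing only on the reducible locus}

Put \(c=p-1-a\), so that \(4\leq c\leq p-3\). The definitions in
Section~\ref{sec:ghost} give the following data.
\[
\begin{array}{ccl}
\toprule
b&(\nu_1,\nu_2)&\text{ghost coefficients}\\
\midrule
1&(1,a+1)&g_1=w-w_{a+4}\\[1mm]
c&(0,c)&g_1=w-w_{c+2},\qquad g_2=\prod_{i=1}^c(w-w_{c+2+i(p-1)})\\[1mm]
c+1&(1,c+1)&g_1=(w-w_{c+4})(w-w_{c+3+p})\\
\bottomrule
\end{array}
\]
For \(b=c\) and \(k=c+2\), one has \(\Delta'_{k,\pm1}=c/2\) and
\(\Delta'_{k,0}=0\). For \(b=c+1\) and \(k=c+4\), one has
\(\Delta'_{k,\pm1}=c/2+1\) and \(\Delta'_{k,0}=1\). Both holes therefore
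have depth \(c/2\). The hole centred at \(w_{c+3+p}\) has depth
\(\delta_{c+3+p,2}\geq5/2\).

Write \(\DD_k\) for the open disc \(v(w-w_k)>1\), which depends only on
\(k\) modulo \(p\). Every hole lies in one such disc. Let \(\xi\) be the
Gauss point of the disc \(v(w)\geq1\).

\begin{proposition}\label{prop:key}
Suppose that \(Z\) maps into a component \(X\) of \(\Spec R\). Let
\(h\in\cO(X)\) be a non-unit whose zero locus is contained in \(D\). Then
\(h\) vanishes at a point of \(\cH_Z(w_2)\).
\end{proposition}

\begin{proof}
Suppose not. All the \(Z^b\) map into \(X\). Let \(H_1,H_2,H_3,H_4\) be the
norms of \(h\) from the sheets
\[
 Z^c_1,\qquad Z^c_2,\qquad Z^{c+1}_1,\qquad Z^1_1,
\]
respectively. The classes \(0,1,c,c+1\) are distinct modulo \(p-1\). By the
table, Proposition~\ref{prop:twin} applies with \(k=2,3,4,c+3\). The first
case gives \(\cH_Z(w_2)=Z_1^c(w_2)\), and we obtain
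\begin{equation}\label{eq:relations}
\begin{gathered}
 H_1(w_2)\neq0,\qquad H_1(w_3)=H_4(w_3),\qquad H_4(w_4)=H_3(w_4),\\
 H_2(w_{c+3})=H_3(w_{c+3}).
\end{gathered}
\end{equation}

\emph{Regions without zeros.}
The following parts of the eigencurve are defined over the indicated
regions, and their slopes are read from the ghost coefficients.
\[
\begin{array}{llc}
\toprule
&\text{region}&\text{slope}\\
\midrule
Z^c_1&\cW\smallsetminus\DD_{c+2}&\min\{v(w),1\}\\
Z^c_{(0,2]}&\DD_{c+2}&\leq c\\
Z^c_2&\DD_{c+3}&c-1\\
Z^1_1&\DD_3\cup\DD_4&1\\
Z^{c+1}_1&\DD_4&2\\
Z^{c+1}_1&v(w-w_{c+3})>2&3\\
\bottomrule
\end{array}
\]
By Proposition~\ref{prop:reducible}(1), a zero of \(h\) has weight
\(w_{k,\zeta}\) and slope \(k-1\geq1\). In every row this forces
\(v(w)\geq1\), so that \(\zeta=1\). In the first row it forces \(w=w_2\),
which is excluded by \eqref{eq:relations}. In the other rows, no \(w_k\)
with \(k-1\) equal to the slope lies in the region. Thus \(h\) has no zero
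in any of the six cases.

\emph{The first sheet.}
By the first two rows, \(H_1\) is a unit on the annulus
\(\cV_1^c=\{0<v(w-w_{c+2})<c/2\}\). Hence
\(v(H_1)=\sigma v(w-w_{c+2})+\tau\) for constants \(\sigma\) and \(\tau\).
The element \(h\) divides a power of \(f\) in \(\cO(X)\), so
Proposition~\ref{prop:reducible}(2) gives \(\tau=0\). Since \(h\) is not a
unit, \(\sigma>0\).

A function without zeros on \(\DD_k\) has constant valuation there, equal to
its valuation at \(\xi\). The fourth and fifth rows and
\eqref{eq:relations} therefore give
\begin{equation}\label{eq:gauss}
 v(H_3(\xi))=v(H_4(\xi))=v(H_1(w_3))=\sigma .
\end{equation}

\emph{Passing to the second sheet.}
For \(1<y<c/2\), let \(\phi_i(y)\) be the valuation of \(H_i\), for
\(i=1,2\), at the Gauss point of the disc of depth \(y\) about \(w_{c+2}\).
On the smooth curve \(Z^c_{(0,2]}|_{\DD_{c+2}}\), both \(h\) and \(U\) are
units. By the slope formula \cite[Theorem~5.15]{BPR}, \(v(h)\) and \(v(U)\)
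are harmonic on a skeleton of this curve. For \(y\) outside a discrete set,
the part over a thin annulus around depth \(y\) is a disjoint union of
annuli \(e\). If \(e\) has degree \(d_e\), differentiation along it is
\(\partial_e=d_e\,d/dy\). Summation by parts on the finite graph lying over
the disc gives
\[
 \sum_e\partial_ev(h)=0,\qquad
 \sum_e\bigl(v(h)\,\partial_ev(U)-v(U)\,\partial_ev(h)\bigr)=0 .
\]
Here \(v(U)=y\) on the first sheet and \(v(U)=c-y\) on the second. The two
identities become
\[
 \phi_1'+\phi_2'=0,\qquad \phi_1-y\phi_1'-\phi_2-(c-y)\phi_2'=0 .
\]
Since \(\phi_1=\sigma y\), we get \(\phi_2=\sigma(c-y)\), and so
\(v(H_2(\xi))=(c-1)\sigma\). The third row and \eqref{eq:relations} now give
\begin{equation}\label{eq:high}
 v(H_3(w_{c+3}))=(c-1)\sigma .
\end{equation}

\emph{The contradiction.}
On an annulus, the valuation of an analytic function at Gauss points is a
concave function of the depth. On \(\cA\), the function \(v(H_3)\) is
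nonnegative, and its value at depth \(1\) is \(\sigma\). Its slope on
arriving at \(\xi\) is therefore at most \(\sigma\). This slope is the sum
of the initial slopes of \(v(H_3)\) into the residue discs at \(\xi\). The
initial slope into a disc without holes is nonnegative, and the only discs
with holes are \(\DD_{c+3}\) and \(\DD_{c+4}\).

By \eqref{eq:high} and the last row, \(v(H_3)\) equals \((c-1)\sigma\) at
depth \(2\) about \(w_{c+3}\). No hole meets the annulus
\(1<v(w-w_{c+3})<2\). By \eqref{eq:gauss} and concavity, the initial slope
into \(\DD_{c+3}\) is at least \((c-2)\sigma\). The initial slope into
\(\DD_{c+4}\) is consequently at most \(-(c-3)\sigma\). By concavity again,
the limit of \(v(H_3)\), as the depth about \(w_{c+4}\) increases to
\(c/2\), is at most
\[
 \sigma-(c-3)\Bigl(\frac c2-1\Bigr)\sigma\leq0 .
\]
However, the points concerned lie in the quasi-compact subspace
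\(\{v(w)\geq1,\ v(U)\leq c\}\) of \(Z^{c+1}\). Since \(h\) belongs to the
maximal ideal, \(v(h)\) has a positive lower bound there. This is a
contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let \(X\) be a normal modular component. It contains the point of an
eigenform of level \(\Gamma_0(N)\), and by Section~\ref{sec:setup}(7) no
other component contains this point. At least one stabilization of the
eigenform is non-ordinary, and a component of the eigencurve through it maps
into \(X\). By Proposition~\ref{prop:limit}, this proves the lower bound for
all \(b\), and we may assume \(b=0\) for the upper bound.

Let \(Z_{(1)},\ldots,Z_{(n)}\) be the non-ordinary components of \(\cE_0\)
mapping into \(X\). By Proposition~\ref{prop:reducible}(1), \(f\) is nonzero
on \(X\). The Hida families in \(\cH_{Z_{(i)}}\) lie in \(X\). By
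Proposition~\ref{prop:reducible}(3) and the equality \(\dim X=3\), their
closures are distinct prime divisors occurring in
\(\operatorname{div}(f)\). Let \(D_i\) be the part of
\(\operatorname{div}(f)\) supported on them. The divisors \(D_i\) are
effective and nonzero, and no two have a common component.

Suppose that \(n>t+1\). Then there are integers \(e_i\), not all zero and
with \(e_n=0\), such that \(\sum_ie_iD_i\) is the divisor of a rational
function \(h_0\). Choose \(i_0\) with \(e_{i_0}\) minimal, so that
\(e_{i_0}\leq0\), and put
\[
 h=h_0f^{-e_{i_0}} .
\]
The divisor of \(h\) is effective, nonzero, and supported on \(D\), and it
has no component in common with \(D_{i_0}\). Since \(X\) is normal, \(h\) is
a non-unit of \(\cO(X)\).

By Proposition~\ref{prop:key}, \(h\) vanishes at a point of
\(\cH_{Z_{(i_0)}}(w_2)\). A component of \(\operatorname{div}(h)\) and a
component of \(D_{i_0}\) then both pass through this point. This contradicts
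Proposition~\ref{prop:reducible}(3). Hence \(n\leq t+1\).

If \(\bar\rho\) is unobstructed, then \(X=\Spec R\) is regular for every
choice of \(E\). Its class group vanishes, so there is exactly one
non-ordinary component. It is geometrically irreducible by our choice of
\(E\).
\end{proof}

\begin{thebibliography}{99}

\bibitem{An}
J. An,
\emph{Slope distributions of \(\mathcal L\)-invariants for modular forms},
arXiv preprint arXiv:2411.03278.

\bibitem{BPR}
M. Baker, S. Payne, and J. Rabinoff,
\emph{On the structure of non-Archimedean analytic curves},
Contemp. Math. 605 (2013), 93--121.

\bibitem{Bel}
R. Bellovin,
\emph{Cohomology of \((\varphi,\Gamma)\)-modules over pseudorigid spaces},
arXiv preprint arXiv:2102.04820.

\bibitem{BP}
J. Bergdall and R. Pollack,
\emph{Slopes of modular forms and the ghost conjecture},
Int. Math. Res. Not. IMRN (2019), no.~4, 1125--1144.

\bibitem{Col1}
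R. Coleman,
\emph{Classical and overconvergent modular forms},
Invent. Math. 124 (1996), 215--241.

\bibitem{Col2}
R. Coleman,
\emph{Classical and overconvergent modular forms of higher level},
J. Th\'eor. Nombres Bordeaux 9 (1997), 395--403.

\bibitem{CM}
R. Coleman and B. Mazur,
\emph{The eigencurve},
in Galois representations in arithmetic algebraic geometry,
London Math. Soc. Lecture Note Ser. 254 (1998), 1--113.

\bibitem{CS}
R. Coleman and W. Stein,
\emph{Approximation of eigenforms of infinite slope by eigenforms of finite
slope}, in Geometric aspects of Dwork theory, de Gruyter, 2004, 437--449.

\bibitem{FvdP}
J. Fresnel and M. van der Put,
\emph{Rigid analytic geometry and its applications},
Progr. Math. 218, Birkh\"auser, 2004.

\bibitem{GM}
F. Gouv\^ea and B. Mazur,
\emph{On the density of modular representations},
in Computational perspectives on number theory,
AMS/IP Stud. Adv. Math. 7 (1998), 127--142.

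\bibitem{Hida}
H. Hida,
\emph{Galois representations into \(\GL_2(\Z_p[\![X]\!])\) attached to
ordinary cusp forms}, Invent. Math. 85 (1986), 545--613.

\bibitem{JN}
C. Johansson and J. Newton,
\emph{Extended eigenvarieties for overconvergent cohomology},
Algebra Number Theory 13 (2019), 93--158.

\bibitem{Kis}
M. Kisin,
\emph{Overconvergent modular forms and the Fontaine--Mazur conjecture},
Invent. Math. 153 (2003), 373--454.

\bibitem{LTXZ1}
R. Liu, N. X. Truong, L. Xiao, and B. Zhao,
\emph{A local analogue of the ghost conjecture of Bergdall--Pollack},
Peking Math. J. 7 (2024), 247--344.

\bibitem{LTXZ2}
R. Liu, N. X. Truong, L. Xiao, and B. Zhao,
\emph{Slopes of modular forms and geometry of eigencurves},
arXiv preprint arXiv:2302.07697.

\bibitem{NT1}
J. Newton and J. Thorne,
\emph{Symmetric power functoriality for holomorphic modular forms},
Publ. Math. Inst. Hautes \'Etudes Sci. 134 (2021), 1--116.

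\bibitem{NT2}
J. Newton and J. Thorne,
\emph{Adjoint Selmer groups of automorphic Galois representations of unitary
type}, J. Eur. Math. Soc. 25 (2023), 1919--1967.

\bibitem{Wang}
L. Wang,
\emph{The local ghost theorem in the tr\`es ramifi\'ee case},
arXiv preprint arXiv:2609.16714.

\end{thebibliography}
\end{document}
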